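\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Liouville theorems for polyharmonic equations]{Liouville theorems for polyharmonic equations on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the nonnegative solutions of $(-\Delta)^k u=u^p$, $k\geq 2$, on complete manifolds with nonnegative Ricci curvature, for all $p>1$ up to the critical exponent. For subcritical $p$ the only solution is zero. For critical $p$ a nonzero solution exists only on Euclidean space, where it is a standard bubble. Nothing is assumed about growth, energy or the signs of $\Delta^j u$. Both results come from a sharp comparison inequality between Riesz potentials of consecutive orders.
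\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold with $Ric\geq 0$. Given an integer $k\geq 1$ and $p>1$, consider
\begin{equation}\label{eq}
(-\Delta)^k u=u^p,\qquad 0\leq u\in C^{2k}(M).
\end{equation}
It is convenient to replace $p$ by the real number
\[
N:=2k\,\frac{p+1}{p-1}>2k,\qquad\text{so that}\qquad p=\frac{N+2k}{N-2k}.
\]
The exponent $p$ is \emph{subcritical} if $N>n$, and \emph{critical} if $N=n$. Thus every $p>1$ is subcritical when $n\leq 2k$.

The basic example is $M=\R^n$ with $N=n$. There (\ref{eq}) is the constant Q-curvature equation for the GJMS operator of order $2k$, and it is solved by the \emph{bubbles}
\begin{equation}\label{bubble}
u=\left(\frac{\Gamma(\frac n2+k)}{\Gamma(\frac n2-k)}\right)^{\frac{n-2k}{4k}}\left(\frac{2\lambda}{1+\lambda^2|x-x_0|^2}\right)^{\frac{n-2k}{2}},\qquad \lambda>0,\ x_0\in\R^n.
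\end{equation}
The following results are known.

\begin{theorem}[\cite{GS,CGS,Lin,WX,MWW}]\label{known}
Let $n>2k$ and let $u$ solve (\ref{eq}). If $p$ is subcritical, then $u\equiv0$, provided that $k\leq2$ or $M=\R^n$. If $p$ is critical and $M=\R^n$, then $u$ is zero or a bubble.
\end{theorem}

On manifolds, the subcritical case $k=1$ is the 1981 theorem of Gidas and Spruck \cite{GS}, and the case $k=2$ is recent work of Ma, Wu and Wu \cite{MWW}. The Euclidean results of Lin \cite{Lin} and Wei and Xu \cite{WX} use moving planes, which need the reflections of $\R^n$. On manifolds one has relied instead on identities in the style of Obata \cite{Ob}, found one order at a time. On closed Einstein manifolds such identities were obtained by V\'etois \cite{Ve} for $k=2$ (see also \cite{Ca}) and by Lin and Wu \cite{LW} for $k=3$. To our knowledge, the Gidas--Spruck theorem on manifolds has remained open for $k\geq3$. We prove it in all orders.

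\begin{theorem}\label{mth1}
Let $(M^n,g)$ be complete with $Ric\geq0$, and let $k\geq2$. If $p>1$ and $(n-2k)p<n+2k$, then every solution of (\ref{eq}) is identically zero.
\end{theorem}

At the critical exponent one expects a solution to force flatness. For $k=1$ this was proved by Catino and Monticelli \cite{CM} for solutions of finite energy, and by Ciraolo, Farina and Polvara \cite{CFP} for $n\leq5$. See \cite{LiJ} for an unconditional second order classification on the Heisenberg group. For $k\geq 2$ we obtain rigidity in every dimension, with no condition on the solution.

\begin{theorem}\label{mth2}
Let $(M^n,g)$ be complete with $Ric\geq0$, and let $k\geq2$, $n>2k$, $p=\frac{n+2k}{n-2k}$. If (\ref{eq}) has a solution $u\not\equiv0$, then $(M,g)$ is isometric to $\R^n$ and $u$ is a bubble.
\end{theorem}

The proofs use $k\geq2$, and we claim nothing new for $k=1$. They rest on a comparison between different orders. For $0<\gamma<\frac N2$ put $a_\gamma=\frac N2-\gamma$, $s_\gamma=\frac N2+\gamma$, and define the normalized Riesz potential
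\[
G_\gamma F:=\frac{\Gamma(s_\gamma)}{\Gamma(a_\gamma)\Gamma(\gamma)}\int_0^\infty t^{\gamma-1}e^{t\Delta}F\,dt.
\]
For a positive function $v$ put
\[
v_\gamma:=(G_\gamma v^{s_\gamma})^{1/a_\gamma},\qquad q[v]:=\frac2N\phi\Delta\phi-|\nabla\phi|^2\quad\text{where }\phi=\frac1v.
\]
When $N=n$ and $g$ is scalar flat, $n(n-1)q[v]$ is the scalar curvature of $v^2g$.

\begin{theorem}\label{mth3}
Let $(M^n,g)$ be complete with $Ric\geq0$, and let $N\geq n$ and $1<\gamma<\frac N2$ be real numbers. If $v>0$ is smooth and $e^{t\Delta}v^{s_\gamma}\leq Ct^{-s_\gamma/2}$ on $M$ for all $t>0$, then
\begin{equation}\label{comp}
q[v_\gamma]\geq\left(\frac{v_{\gamma-1}}{v_\gamma}\right)^{\kappa_\gamma},\qquad \kappa_\gamma:=\frac2N s_\gamma(a_\gamma+1)>2.
\end{equation}
Equality holds for $M=\R^n$, $N=n$ and $v=2/(1+|x|^2)$.
\end{theorem}

The idea behind Theorem \ref{mth3} is taken from Zhou \cite{Zh}, who compares fractional Q-curvatures of different orders on Poincar\'e--Einstein manifolds. Zhou finds how the solutions of two orders are related in the model space, carries this relation to the manifold as a barrier, and applies the maximum principle. We do the same with the Euclidean model. Our barrier lives on the tangent bundle and contains the Harnack expression of Li and Yau \cite{LY}. On $\R^n$, inequality (\ref{comp}) is a form of the Carlson--Levin inequality \cite{Le}.

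Applying (\ref{comp}) for $\gamma=2,\dots,k$ reduces (\ref{eq}) to second order, where Obata's identity and the P-function of \cite{CFP} are available. The pairing of a pointwise inequality with an integral formula is modelled on Ros \cite{Ro}. Our selection of concentration points is a version of the doubling lemma of \cite{PQS}, and Lemma \ref{iso} plays the role of the passage from isolated to isolated simple blow-up in the theory of Schoen and Li \cite{LiY}.

Section \ref{model} treats the model, and Section \ref{sc} proves Theorem \ref{mth3}. Section \ref{sk} derives an integral inequality for solutions of (\ref{eq}). Theorems \ref{mth1} and \ref{mth2} are proved in Sections \ref{sub} and \ref{crit}. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$, $N$ and the order. We use the Bishop--Gromov inequality without comment.

\section{Euclidean Space $\R^N$}\label{model}

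In this section and the next, $1<\gamma<\frac N2$, $a=a_\gamma$ and $s=s_\gamma$. We write
\[
G_{\gamma-1}=\int_0^\infty e^{t\Delta}\,d\omega(t),\qquad d\omega=\frac{\Gamma(s-1)}{\Gamma(a+1)\Gamma(\gamma-1)}\,t^{\gamma-2}dt.
\]
For $b>0$ and $t,z\geq0$ define
\[
\Theta(t,z):=\frac1{\Gamma(s-1)}\int_0^\infty\lambda^{s-2}(1+4\lambda t)^{-N/2}\exp\left(-\lambda b-\frac{\lambda z}{1+4\lambda t}\right)d\lambda.
\]
If $N$ is an integer, $\Theta(t,|y|^2)$ is the heat flow of $(b+|y|^2)^{1-s}$ on $\R^N$. The next lemma holds for real $N$.

\begin{lemma}\label{theta}
We have $\Theta(0,z)=(b+z)^{1-s}$, $\Theta_t=4z\Theta_{zz}+2N\Theta_z$, $0<\Theta\leq Cb^{1-\gamma}t^{-N/2}$, and
\[
\int_0^\infty\Theta(t,z)\,d\omega(t)=(4b)^{1-\gamma}(b+z)^{-a-1}.
\]
\end{lemma}

\begin{proof}
The first three statements are read off from the integrand. For the last, replace the variable $t$ by $\lambda'=\lambda/(1+4\lambda t)$. The integral becomes
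\[
\frac{4^{1-\gamma}}{\Gamma(a+1)\Gamma(\gamma-1)}\iint_{0<\lambda'<\lambda}(\lambda-\lambda')^{\gamma-2}(\lambda')^{a}e^{-(\lambda-\lambda')b-\lambda'(b+z)}\,d\lambda\,d\lambda',
\]
which is a product of two Gamma integrals.
\end{proof}

The relation between the two orders starts from Young's inequality
\begin{equation}\label{young}
F^{1-1/s}\leq\frac{s-1}{s}\,\ell F+\frac1s\,\ell^{1-s},\qquad F\geq0,\ \ell>0,
\end{equation}
with equality when $F=\ell^{-s}$. Take $\ell=b+|y|^2$ on $\R^N$ and apply $e^{t\Delta}$. The term $\ell^{1-s}$ becomes $\Theta$, and with $f=e^{t\Delta}F$,
\[
e^{t\Delta}(\ell F)=(b+|y|^2+2Nt)f+4t\langle y,\nabla f\rangle+4t^2\Delta f.
\]
The right side makes sense on $M$ if $y$ is read as a tangent vector. This gives our barrier.

\section{$G_\gamma$ vs. $G_{\gamma-1}$}\label{sc}

Let $h_t(x,y)$ be the heat kernel of $M$, and $d=d(x,y)$. We use the following standard facts \cite{LY,Gr}. The kernel has total mass one, and
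\begin{equation}\label{gauss}
h_t\geq\frac{c\,e^{-d^2/3t}}{|B(x,\sqrt t)|},\qquad h_t+\sqrt t\,|\nabla h_t|+t|\Delta h_t|\leq\frac{C\,e^{-d^2/5t}}{|B(x,\sqrt t)|}.
\end{equation}
Every positive solution $f$ of the heat equation on $M\times(0,\infty)$ satisfies, for $t_1<t_2$,
\begin{equation}\label{ly}
\frac{|\nabla f|^2}{f}\leq\Delta f+\frac n{2t}f,\qquad f(x,t_1)\leq\Big(\frac{t_2}{t_1}\Big)^{n/2}e^{d^2/4(t_2-t_1)}f(y,t_2).
\end{equation}
Two consequences of (\ref{gauss}) are
\begin{gather}
\sqrt t\,|\nabla h_t|+t|\Delta h_t|+t^{-1/2}d\,h_t\leq Ch_{2t},\label{k1}\\
h_t(x,y)\leq Ch_{4(t+r^2)}(x',y)\quad\text{if }d(x,x')\leq r\text{ and }\max\{\sqrt t,d(x,y)\}\geq r/4.\label{k2}
\end{gather}

\begin{lemma}\label{barrier}
Let $N\geq n$, let $F\geq0$ be smooth with $\int_{B(o,R)}F$ of polynomial growth in $R$, and let $f=e^{t\Delta}F$. For $b,t,\mu>0$ and $\xi\in T_xM$ put
\[
A:=(b+|\xi|^2+2Nt)f+4t\langle\xi,\nabla f\rangle+4t^2\Delta f.
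\]
Then
\[
\Phi_\mu:=\frac{s-1}s\,\mu A+\frac1s\,\mu^{1-s}\Theta(t,|\xi|^2)-e^{t\Delta}(F^{1-1/s})\geq0.
\]
\end{lemma}

\begin{proof}
Replacing $F$ by $\mu^sF$, we may take $\mu=1$. By (\ref{gauss}) and dominated convergence, we may take $F$ compactly supported. Introduce a variable $\sigma\geq0$ and replace $|\xi|^2$ by $z=|\xi|^2+\sigma$ in $A$ and $\Phi_1$. For $\vartheta>0$ consider
\[
\Psi=\Phi_1+\vartheta\big(1+z+(2N+1)t\big)\qquad\text{on }TM\times[0,\infty)_\sigma\times[0,t_*].
\]
It is positive at $t=0$ by (\ref{young}). The functions $f$, $|\nabla f|$, $\Delta f$ and $e^{t\Delta}(F^{1-1/s})$ are bounded and tend to zero as $x\to\infty$, uniformly in $t\leq t_*$. So $\Psi$ is positive outside a compact set.

Suppose that $\Psi$ has a negative minimum, at $(x,\xi,\sigma,t)$ with $t>0$. Rotating $\xi$ shows that $\langle\xi,\nabla f\rangle=-|\xi||\nabla f|$ there. Hence $Ric(\xi,\nabla f)\leq0$. Extend $\xi$ to a local vector field with $\nabla\xi=\mathrm{id}$ and $\Delta\xi=0$ at $x$, and set
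\[
\square=\partial_t-\Delta-4\sigma\partial_\sigma^2-2(N-n)\partial_\sigma.
\]
Since $N\geq n$, we have $\square\Psi\leq0$ at the minimum, also when $\sigma=0$. At the same point $\nabla z=2\xi$ and $\Delta z=2n$. So $\square z=-2N$, and $\square\Theta(t,z)=0$ by Lemma \ref{theta}. Moreover
\begin{align*}
\square\big((b+z+2Nt)f\big)&=-4\langle\xi,\nabla f\rangle,\qquad \square(4t^2\Delta f)=8t\Delta f,\\
\square\big(4t\langle\xi,\nabla f\rangle\big)&=4\langle\xi,\nabla f\rangle-8t\Delta f-4t\,Ric(\xi,\nabla f).
\end{align*}
Thus $\square A\geq0$ and $\square\Psi\geq\vartheta$, a contradiction. Let $\vartheta\to0$ and set $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth3}]
Let $F=v^s$, $U=G_\gamma F=\phi^{-a}$ and $q=q[v_\gamma]$. Since $s/2>\gamma$, the hypothesis and (\ref{k1}) show that $U$ is smooth and justify differentiating and integrating by parts below. We have
\[
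\int tf\,d\omega=\frac{(\gamma-1)U}{a(s-1)},\qquad\int t^2\Delta f\,d\omega=-\gamma\int tf\,d\omega,
\]
\begin{equation}\label{lap}
G_{\gamma-1}F=\int f\,d\omega=\frac{-\Delta U}{a(s-1)}=\frac{\phi^{-a-2}}{s-1}\Big(\frac N2q+(\gamma-1)|\nabla\phi|^2\Big).
\end{equation}
Therefore, with $\ell=b+|\xi|^2$,
\[
(s-1)\int A\,d\omega=\phi^{-a-2}\Big[\ell\Big(\frac N2q+(\gamma-1)|\nabla\phi|^2\Big)+4(\gamma-1)\big(\phi^2-\phi\langle\xi,\nabla\phi\rangle\big)\Big].
\]
Fix a point and $\theta>0$, and choose
\begin{equation}\label{par}
\ell=\frac{4\phi^2}{\theta+|\nabla\phi|^2},\qquad\xi=\frac{\ell\,\nabla\phi}{2\phi},\qquad b=\frac{\theta\ell^2}{4\phi^2},\qquad\mu=\frac\phi\ell\,\theta^{-\gamma/s}.
\end{equation}
The bracket becomes $\ell\big(\frac N2q+(\gamma-1)\theta\big)$. Using Lemma \ref{theta} and $F^{1-1/s}=v^{s_{\gamma-1}}$, we get
\begin{equation}\label{def}
0\leq\int\Phi_\mu\,d\omega=\frac{v_\gamma^{a+1}}{s}\,\theta^{-\gamma/s}\Big(\frac N2q+\gamma\theta\Big)-v_{\gamma-1}^{a+1}.
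\end{equation}
If $q\leq0$, letting $\theta\to0$ contradicts $v_{\gamma-1}>0$. So we may take $\theta=q$, which gives (\ref{comp}). Note that $\kappa_\gamma-2=\frac2Na(s-1)>0$. For $v=2/(1+|x|^2)$ on $\R^N$, the computation in Lemma \ref{theta} gives $v_{\gamma-1}=v_\gamma=v$, and $q[v]=1$.
\end{proof}

\section{$(-\Delta)^k$ vs. $-\Delta$}\label{sk}

From now on $k\geq2$, $N\geq n$, $a=a_k$, $s=s_k=ap$, and $u\not\equiv0$ solves (\ref{eq}). In particular $N>4$. Define $v$ by
\[
u=\big(\Gamma(s)/\Gamma(a)\big)^{1/(p-1)}v^a.
\]
We first pass to an integral equation. On $\R^n$ this step is in \cite{WX,CDM}.

\begin{lemma}\label{rep}
The function $v$ is positive and smooth, and $v^a=G_kv^s$. For $0\leq j<k$, $(-\Delta)^jv^a$ is a positive constant multiple of $G_{k-j}v^s$. Moreover $e^{t\Delta}v^\sigma\leq Ct^{-\sigma/2}$ for $0<\sigma\leq s$.
\end{lemma}

\begin{proof}
Fix a center, and let $u_j=(-\Delta)^ju$ and $m_j(r)=\int_{B_r}|u_j|$. For $r,\delta>0$ there is $\eta\in C_c^\infty(B_{r+\delta})$ with $0\leq\eta\leq1$, $\eta=1$ on $B_r$ and $\delta|\nabla\eta|+\delta^2|\Delta\eta|\leq C$. Indeed, compose $e^{c\delta^2\Delta}1_{B_{r+\delta/2}}$ with a fixed function and use (\ref{gauss}). For $0\leq j<k$ we have
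\begin{equation}\label{duh}
\eta u_j=e^{t\Delta}(\eta u_j)-\int_0^te^{t'\Delta}\Delta(\eta u_j)\,dt',\qquad\Delta(\eta u_j)=-\eta u_{j+1}+2\dv(u_j\nabla\eta)-u_j\Delta\eta.
\end{equation}
By (\ref{k1}), $e^{t\Delta}\dv$ and $e^{t\Delta}\Delta$ have norms at most $Ct^{-1/2}$ and $Ct^{-1}$ on $L^1$. Let $1\leq j<k$ and $t=\vartheta^2\delta^2$ with $\vartheta<1$. We estimate $e^{t\Delta}(\eta u_j)$ by the second identity with $j-1$ in place of $j$, and obtain
\[
m_j(r)\leq C\big(\vartheta^{-2}\delta^{-2}m_{j-1}+\vartheta m_j+\vartheta^2\delta^2m_{j+1}\big)(r+\delta).
\]
Put $S_j=\sup_{0<r<R}(R-r)^{a+2j}m_j(r)$ and take $\delta=(R-r)/2$. For small $\vartheta$ this gives $S_j\leq\vartheta S_{j+1}+C_\vartheta S_{j-1}$. By induction on $j$, $S_j\leq\vartheta S_{j+1}+C_\vartheta S_0$ for every $\vartheta>0$.

Since $u_k=u^p\geq0$, we have $m_k(r)\leq-\int u_{k-1}\Delta\eta$, so $S_k\leq CS_{k-1}$. Hence $S_j\leq CS_0$ for all $j\leq k$. H\"older's inequality gives $S_0\leq S_k^{1/p}|B_R|^{1-1/p}$, so $S_j\leq C|B_R|$. Thus the mean of $|u_j|$ over any ball of radius $r$ is at most $Cr^{-a-2j}$. By (\ref{gauss}), $e^{t\Delta}|u_j|\leq Ct^{-a/2-j}$.

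Now let $r=\delta\to\infty$ in (\ref{duh}), and then $t\to\infty$. We obtain $u_j=\int_0^\infty e^{t\Delta}u_{j+1}\,dt$, and so $u_j>0$ by descending induction. Tonelli's theorem gives the formulas in the lemma. Smoothness follows from elliptic regularity, and the last claim from Jensen's inequality.
\end{proof}

So $v_k=v$, and Theorem \ref{mth3} applies for $\gamma=2,\dots,k$. Set $v_0=v$. For any positive $f$,
\begin{equation}\label{yam}
-\Delta f^{a_1}=\tfrac{N(N-2)}4\,q[f]\,f^{a_1+2}.
\end{equation}
Hence (\ref{comp}) also holds for $\gamma=1$, with equality and $\kappa_1=\frac{N+2}2$. For the rest of the paper we write
\[
w=v_1,\qquad\phi=1/w,\qquad q=q[w]>0,\qquad\eps=q-1,\qquad\tau=\tfrac2{N+2},\qquad\text{so that }v=wq^\tau.
\]

\begin{lemma}\label{hardy}
For every compactly supported Lipschitz function $\eta$,
\[
\int\eps\,w^N\eta^2+\frac4{N(N-2)}\int w^{N-2}|\nabla\eta|^2\geq0.
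\]
\end{lemma}

\begin{proof}
For smooth $U>0$ we have $\int|\nabla(U\eta)|^2=\int U^2|\nabla\eta|^2-\int\eta^2U\Delta U$. Taking $U=v_j^{a_1}$ and using (\ref{yam}) and (\ref{comp}), we get for compactly supported $\psi$
\[
\frac4{N(N-2)}\int|\nabla\psi|^2\geq\int V_j\psi^2,\qquad V_j:=v_{j-1}^{\kappa_j}v_j^{2-\kappa_j},\qquad1\leq j\leq k.
\]
Choose $\lambda_1,\dots,\lambda_k>0$ with sum one and $\lambda_{j+1}\kappa_{j+1}=\lambda_j(\kappa_j-2)$ for $2\leq j\leq k$, where the index $k+1$ means $1$. Since $v_k=v_0$, only $v_1$ survives in $\prod V_j^{\lambda_j}$. By homogeneity this product is $w^2$. So $\sum\lambda_jV_j\geq w^2$, and the last inequality holds with $w^2$ in place of $V_j$. Now take $\psi=w^{a_1}\eta$ and use the first identity again.
\end{proof}

We measure the distance of $v$ from a bubble by
\[
\mathcal D:=\frac1s\Big(\frac N2q[v]+k\Big)v^{N+1}-v^sG_{k-1}v^{s-1},\qquad\mathcal B:=|\nabla^2\phi|^2-\frac1N(\Delta\phi)^2\geq\Big(\frac1n-\frac1N\Big)(\Delta\phi)^2.
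\]
By (\ref{def}) with $\gamma=k$ and $\theta=1$, we have $\mathcal D=v^s\int\Phi_\mu\,d\omega\geq0$. Define the nonnegative measure
\[
d\nu:=\big(\mathcal D+w^{N+1}\eps^2+w^{N-1}\mathcal B\big)\,d\mathrm{vol}.
\]
Given $o\in M$ and $R>0$, let
\[
\zeta=\min\{1,(2-d(o,\cdot)/R)_+\},\qquad\chi=\zeta^{N+3},\qquad\Omega=B(o,2R)\setminus B(o,R).
\]
Writing $G_{k-1}(x,y)$ for the kernel of $G_{k-1}$, we define the error terms
\begin{align*}
E_0&:=\iint G_{k-1}(x,y)\big(\chi(y)-\chi(x)\big)_+v^s(x)v^{s-1}(y)+\frac1R\int_\Omega\zeta^{N+2}v^{s-1}|\nabla v^a|,\\
E_i&:=R^{-i}\int_\Omega\zeta^{N+3-i}w^{N+1-i}(1+|\nabla\phi|^2),\qquad i=1,2.
\end{align*}

\begin{proposition}\label{main}
We have $\int\chi\,d\nu\leq C(E_0+E_1+E_2)$.
\end{proposition}

\begin{proof}
We bound $\mathcal E:=\int\chi(v^{N-3}|\nabla v|^2-v^{N+1})$ from both sides. We use that, for $\psi=1/f$,
\begin{equation}\label{div1}
\dv(\psi^{-N}\nabla\psi)=\tfrac N2\psi^{-N-1}\big(q[f]-|\nabla\psi|^2\big).
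\end{equation}

\emph{Upper bound.} The kernel is symmetric, so
\[
\int\chi v^{s-1}G_{k-1}v^s\leq\int\chi v^sG_{k-1}v^{s-1}+E_0.
\]
Rewrite the left side by (\ref{lap}) and the right side by the definition of $\mathcal D$. By (\ref{div1}), $\int\chi v^{N+1}q[v]$ and $\int\chi v^{N-3}|\nabla v|^2$ differ by at most $CE_0$. Hence
\begin{equation}\label{up}
\frac ks\,\mathcal E+\int\chi\mathcal D\leq CE_0.
\end{equation}

\emph{Lower bound.} Let $dm=\chi w^{N+1}d\mathrm{vol}$, and put
\[
X=\int\eps^2\,dm,\qquad Y=\int\phi^2\big(\mathcal B+Ric(\nabla\phi,\nabla\phi)\big)dm,\qquad Z=\int\eps\,(q-|\nabla\phi|^2)\,dm.
\]
We write $\approx$ and $\gtrsim$ for equality and inequality up to an error of at most $C\big(E_1+E_2+\sqrt{E_2(X+Y)}\big)$. Let $B=\nabla^2\phi-\frac1N(\Delta\phi)g$, so that $|B|^2\leq\mathcal B$. Since $\nabla q=\frac2N\phi\nabla\Delta\phi-2B\nabla\phi$, Bochner's formula gives Obata's identity
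\[
\dv(\phi^{1-N}B\nabla\phi)=\phi^{1-N}\big(\mathcal B+Ric(\nabla\phi,\nabla\phi)\big)+\tfrac{N-1}2\phi^{-N}\langle\nabla q,\nabla\phi\rangle.
\]
Integrate this against $\chi$, and integrate (\ref{div1}) against $\chi$ and $\chi\eps$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{ids}
\int(q-|\nabla\phi|^2)\,dm\approx0,\qquad\frac N2Z\approx-\int\chi\phi^{-N}\langle\nabla q,\nabla\phi\rangle\approx\frac2{N-1}Y.
\end{equation}

Next let $T=(1+|\nabla\phi|^2)/2\phi$. Then $\frac1N\Delta\phi-T=\eps/2\phi$, and since $n\leq N$,
\begin{equation}\label{T}
\phi\nabla T=(\nabla^2\phi-Tg)\nabla\phi,\qquad|\nabla^2\phi-Tg|^2\leq\mathcal B+\frac{N\eps^2}{4\phi^2}.
\end{equation}
As $|\nabla\phi|^2\leq2\phi T$, it follows that $\int\chi w^{N-2}|\nabla T|^2/T\leq2Y+\frac N2X$. Also $\int\chi\eps w^NT=\int\eps\,dm+\frac12(X-Z)$. So Lemma \ref{hardy} with $\eta=\sqrt{\chi T}$ gives
\[
\int\eps\,dm+\frac{X-Z}2+\frac{2Y}{N(N-2)}+\frac X{2(N-2)}\gtrsim0.
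\]
By (\ref{ids}) and $q\eps=\eps+\eps^2$, this says
\begin{equation}\label{qe}
\int q\eps\,dm\gtrsim\frac{(N-3)X-Z}{2(N-2)}.
\end{equation}

Finally we use $v=wq^\tau$. Let $\beta=(N-1)\tau\in(1,2)$ and $\xi=\nabla\log w$. Completing a square and using $q^{2-\beta}\leq1+(2-\beta)\eps$, we find
\begin{align*}
w^{1-N}v^{N-3}|\nabla v|^2=q^\beta\Big|\xi+\tau\frac{\nabla q}q\Big|^2&\geq2q\Big\langle\xi,\xi+\tau\frac{\nabla q}q\Big\rangle-q^{2-\beta}|\xi|^2\\
&\geq(1+\beta\eps)|\xi|^2+2\tau\langle\xi,\nabla q\rangle.
\end{align*}
By (\ref{ids}), $\int\chi v^{N-3}|\nabla v|^2\gtrsim\int(1+\beta\eps)q\,dm+\tau Z$. On the other hand,
\[
v^{N+1}=w^{N+1}q^{2-\tau}\leq w^{N+1}q\,(1+(1-\tau)\eps).
\]
Subtracting and using (\ref{qe}), we get
\[
\mathcal E\gtrsim\frac{N-2}{N+2}\int q\eps\,dm+\frac{2Z}{N+2}\gtrsim\frac{(N-3)X+3Z}{2(N+2)}.
\]
Since $Z\approx\frac4{N(N-1)}Y$, we conclude that $\mathcal E\geq c(X+Y)-C(E_1+E_2)$. Combine this with (\ref{up}).
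\end{proof}

Two pointwise bounds will control the errors:
\begin{gather}
|\nabla v^a|+\int d(\cdot,y)G_{k-1}(\cdot,y)v^s(y)\,dy\leq C\int_0^\infty t^{k-\frac32}e^{t\Delta}v^s\,dt,\label{p1}\\
w^{N+1-i}|\nabla\phi|^2\leq Cw^{\frac N2-i}\sup_{t>0}e^{t\Delta}v^{s_1},\qquad i=1,2.\label{p2}
\end{gather}
The first follows from (\ref{k1}). For the second, (\ref{k1}) gives $|\nabla w^{a_1}|\leq C\int t^{-1/2}e^{t\Delta}v^{s_1}dt$. Splitting this integral at the optimal time yields $|\nabla w^{a_1}|^2\leq Cw^{a_1}\sup_te^{t\Delta}v^{s_1}$, which is equivalent to (\ref{p2}).

\section{Case $N>n$}\label{sub}

The three lemmas of this section hold for all $N\geq n$. Define the length scale
\[
\varrho(x):=\inf_{y\in M}\Big(d(x,y)+\frac1{v(y)}\Big)\in\Big(0,\frac1{v(x)}\Big].
\]

\begin{lemma}\label{coarse}
We have $e^{t\Delta}v^s\leq C(\varrho^2+t)^{-s/2}$, $|\nabla v^a|\leq C\varrho^{-a-1}$, and
\[
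\int\chi\,d\nu\leq C\sum_{i=1}^2R^{-i}\int\zeta^{N+3-i}\varrho^{i-N-1}.
\]
\end{lemma}

\begin{proof}
On $B(x,\varrho(x)/2)$ we have $v\leq2/\varrho(x)$. For the complement of this ball we use (\ref{k2}) and Lemma \ref{rep}. This proves the first bound for $t\leq\varrho^2$, and for larger $t$ it is in Lemma \ref{rep}. By Jensen's inequality, $e^{t\Delta}v^{s_1}\leq C(\varrho^2+t)^{-s_1/2}$, so $w\leq C/\varrho$. The right side of (\ref{p1}) is at most $C\varrho^{-a-1}$. By convexity, $\chi(y)-\chi(x)\leq(N+3)\zeta(y)^{N+2}d(x,y)/R$. Insert these bounds and (\ref{p2}) into Proposition \ref{main}.
\end{proof}

Fix $L\geq4$ and write $r_x=1/v(x)$. Call $x$ a \emph{peak} if
\[
r_y\geq r_x-\frac{d(x,y)}{2L}\qquad\text{for all }y\in M,
\]
and assign to it the energy $e_x:=r_x^{-N-1}|B(x,r_x)|$. The constants $c,C$ will not depend on $L$ unless marked.

\begin{lemma}\label{peak}
If $x$ is a peak, then $\varrho\geq r_x/2$ on $B(x,r_x)$, and $v\geq cr_x(r_x+d(x,\cdot))^{-2}$ on $M$.
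\end{lemma}

\begin{proof}
The first claim follows from the definitions. For the second, scale so that $r_x=1$ and let $f=e^{t\Delta}v^s$. We have $G_kv^s(x)=1$ and $f(x,t)\leq C(1+t)^{-s/2}$. So $f(x,t_1)\geq c$ for some $t_1\in[c,C]$. By (\ref{ly}), $f(y,t)\geq ct^{-N/2}$ for $t\geq C(1+d(x,y)^2)$. Now integrate against $t^{k-1}dt$.
\end{proof}

For any $y$, a minimizer $x$ of $r_x+d(x,y)/2L$ is a peak, and the minimum is at most $r_y$. Let $\cP$ be a maximal set of peaks with $d(x,x')\geq L\max\{r_x,r_{x'}\}$ for $x\neq x'$. It is nonempty and locally finite. By maximality, every peak $x$ has some $x'\in\cP$ with $r_{x'}\leq2r_x$ and $d(x,x')\leq2Lr_x$. Therefore
\begin{equation}\label{cover}
\min_{x\in\cP}\big(r_x+d(x,z)\big)\leq3L\varrho(z)\qquad\text{for all }z\in M.
\end{equation}
Fix $o\in\cP$ as the center of $\zeta$, and put
\[
\cP_R:=\{x\in\cP:2Lr_x\leq R\zeta(x)\},\qquad\mathcal S_R:=\sum_{x\in\cP_R}\chi(x)e_x<\infty.
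\]

\begin{lemma}\label{sum}
For every $\vartheta>0$,
\[
\int\chi\varrho^{-N-1}\leq C_L(\mathcal S_R+R^{n-N-1}),\qquad\sum_{x\in\cP_R}\chi(x)\,\nu(B(x,r_x))\leq\vartheta\mathcal S_R+C_{L,\vartheta}R^{n-N-1}.
\]
\end{lemma}

\begin{proof}
For $z\in B(o,2R)$ take $x\in\cP$ attaining the minimum in (\ref{cover}). If $r_x+d(x,z)>R\zeta(z)/4L$, then $\zeta(z)/\varrho(z)\leq C_L/R$. Otherwise $\zeta(x)\geq\zeta(z)/2$ and $x\in\cP_R$. Since $\int(r_x+d(x,\cdot))^{-N-1}\leq Ce_x$, the first inequality follows.

The balls $B(x,r_x)$, $x\in\cP_R$, are disjoint, and $\zeta\geq\zeta(x)/2$ on each. So the sum in the second inequality is at most $C\int\chi\,d\nu$. Apply Lemma \ref{coarse}, Young's inequality and the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth1}]
Suppose $u\not\equiv0$ and $N>n$, and take $L=4$. Since $\phi\Delta\phi\geq\frac N2q>0$, we have $\phi^2\mathcal B\geq cq^2$. So the density of $\nu$ is at least
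\[
c\,w^{N+1}(\eps^2+q^2)\geq c\,w^{N+1}q^{2-\tau}=c\,v^{N+1}.
\]
By Lemma \ref{peak}, $\nu(B(x,r_x))\geq ce_x$ for every peak $x$. Lemma \ref{sum} now gives $\mathcal S_R\leq CR^{n-N-1}\to0$ as $R\to\infty$. But $\mathcal S_R\geq e_o>0$ for large $R$.
\end{proof}

\section{Case $N=n$}\label{crit}

When $N=n$, a peak may carry very little of the measure $\nu$. We show that the nearest neighbor of such a peak must be much higher than the peak itself.

\begin{lemma}\label{iso}
For every $\Lambda\geq1$ there is $\delta\in(0,1]$ with the following property. Let $x$ be a peak, $r=r_x$ and $D\geq2$. Suppose that
\[
\nu(B(x,r))\leq\delta e_x,\qquad v\leq\frac\Lambda{r+d(x,\cdot)}\quad\text{on }B(x,Dr).
\]
Then, with constants independent of $\Lambda$ and $L$,
\begin{itemize}
\item[(i)] $|B(x,Dr)|\geq cD^n|B(x,r)|$;
\item[(ii)] $\inf_{B(x,Dr)}v\leq C/(D^2r)$;
\item[(iii)] every peak $x'$ with $d(x,x')=2Dr$ and $r_{x'}\leq Dr/2$ has $r_{x'}\leq CD^{-1/(2a)}r$.
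\end{itemize}
\end{lemma}

\begin{proof}
Write $B_\rho=B(x,\rho)$ and $|y|=d(x,y)$. Scale so that $r=1$, and multiply the volume measure by a constant so that $|B_1|=1$. Let $\alpha=\nu(B_1)\leq\delta$, and choose $x_1\in B_1$ with $\mathcal D(x_1)\leq\alpha$. Put $f=e^{t\Delta}v^s$ and $\mathfrak m(t)=t^{n/2}f(x_1,t)$.

\emph{Step 1. Growth of $\mathfrak m$.} By Lemmas \ref{coarse} and \ref{peak}, $c\leq v\leq C$ and $|\nabla v|\leq C$ at $x_1$. So the parameters (\ref{par}) for $\gamma=k$, $\theta=1$ satisfy $c\leq b,\mu\leq C$ and $|\xi|\leq C$ there. Lemmas \ref{barrier} and \ref{theta} give
\[
\Phi_\mu\geq\Phi_\mu-\Phi_{\mu/2}\geq cA-Ct^{-n/2}.
\]
By (\ref{ly}), $4t|\xi||\nabla f|\leq2|\xi|^2f+2t^2\Delta f+ntf$. Hence $A\geq2t^{2-n/2}\mathfrak m'-Ct^{-n/2}\mathfrak m$. With $\psi=t^{k-2}\Phi_\mu\geq0$, we obtain
\[
\mathfrak m'\leq Ct^a\psi+Ct^{-2}(1+\mathfrak m),\qquad\int_0^\infty\psi\,dt\leq C\alpha.
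\]
As $\mathfrak m(1)\leq C$, Gronwall's lemma gives $\mathfrak m(t)\leq C\big(1+\int_1^t\sigma^a\psi(\sigma)\,d\sigma\big)$. Thus for $t\geq1$ and $0<t'<t$,
\begin{equation}\label{m1}
\mathfrak m(t)\leq C(1+\alpha t^a),\qquad\mathfrak m(t)-\mathfrak m(t')\leq C(\alpha t^a+1/t').
\end{equation}
By Lemma \ref{rep} and Fubini's theorem, for $0\leq j<k$ and $t\geq1$,
\begin{equation}\label{m2}
t^je^{t\Delta}\big((-\Delta)^jv^a\big)(x_1)\leq C\int_t^\infty\sigma^{-a-1}\mathfrak m(\sigma)\,d\sigma\leq C(t^{-a}+\alpha).
\end{equation}
Also $v\geq c$ on $B_1$, so (\ref{gauss}) gives
\begin{equation}\label{m3}
|B_\rho|\geq c\rho^n/\mathfrak m(\rho^2)\qquad\text{for }\rho\geq1.
\end{equation}

\emph{Step 2. If $1\leq K\leq D$ and $\alpha K^{2a}\leq1$, then $\alpha\leq C_\Lambda K^{-2a-1}$.} In this step constants may depend on $\Lambda$, and we may assume that $K$ is large.

Let $2\leq|y|\leq K/2$ and $\rho=|y|/2$. The positive function $U=\sum_{j<k}\rho^{2j}(-\Delta)^jv^a$ satisfies $-\Delta U\leq C\rho^{-2}U$ on $B(y,\rho)$, because $v\leq\Lambda/\rho$ there. The mean value inequality of Li and Schoen \cite{LS} bounds a nonnegative subharmonic function at the center of a ball by $C$ times its mean. Apply it to $U\cosh(\sqrt C z/\rho)$ on $M\times\R_z$. With (\ref{gauss}) and (\ref{m2}) we get $U(y)\leq Ce^{\rho^2\Delta}U(x_1)\leq C\rho^{-2a}$. Hence
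\begin{equation}\label{decay}
v\leq C(1+|y|)^{-2}\qquad\text{on }B_{K/2}.
\end{equation}

Define $R$ by $R^{n-2}=K^{2a+1}$. Since $k\geq2$, we have $2a+1\leq n-3$, so $1\leq R\leq K/8$. We estimate the heat flows of $v^\sigma$, $\sigma\in\{s_1,s\}$, at points $y\in B_{2R}$.

By (\ref{m1}) and (\ref{m3}), $h_t(y,\cdot)\leq Ct^{-n/2}e^{-d^2/5t}$ for $t\leq K^2$. Together with (\ref{decay}), this controls the contribution of $B_{K/2}$ when $t\leq K^2$. By (\ref{k2}), all other contributions are at most $Ce^{t_*\Delta}v^\sigma(x_1)$, where $t_*=4(t+K^2)$. This last quantity is at most $CK^{-2a}t_*^{-(\sigma-a)/2}$. Indeed, the bound holds for $\sigma=s$ by (\ref{m1}) and for $\sigma=a$ by (\ref{m2}), so it holds for $\sigma=s_1$ by H\"older's inequality. Therefore, with $\Omega=B_{2R}\setminus B_R$,
\begin{align*}
e^{t\Delta}v^\sigma&\leq C(R^2+t)^{-n/2}+CK^{-2a}(K^2+t)^{-(\sigma-a)/2}&&\text{on }\Omega,\\
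e^{t\Delta}(v^s1_{M\setminus B_R})&\leq CR^{-2k}(R^2+t)^{-n/2}+CK^{-2a}(K^2+t)^{-k}&&\text{on }B_{2R}.
\end{align*}
Since $s_1-a=k+1\geq3$, the first line gives on $\Omega$
\[
w^{a_1}\leq CR^{2-n},\qquad\sup_te^{t\Delta}v^{s_1}\leq CR^{-n},\qquad|\nabla v^a|\leq CR^{-2a-1},
\]
where the last bound uses (\ref{p1}). The second line gives $G_{k-1}(v^s1_{M\setminus B_R})\leq CR^{2-n}$ on $B_{2R}$.

Now apply Proposition \ref{main} with center $x$ and radius $R$, noting that $|\Omega|\leq CR^n$. By (\ref{p2}), $E_i\leq CR^{i-n}$ for $i=1,2$. By (\ref{decay}), the second term of $E_0$ is at most $CR^{-n}$. The first term is at most
\[
\int_{B_{2R}}v^{s-1}G_{k-1}(v^s1_{M\setminus B_R})\leq CR^{2-n},
\]
because $2(s-1)>n$. Hence $\alpha\leq CR^{2-n}=CK^{-2a-1}$.

\emph{Step 3. Conclusion.} If $\alpha D^{2a}>1$, Step 2 with $K=\alpha^{-1/(2a)}$ gives $1\leq C_\Lambda\alpha^{1/(2a)}$, which is false for small $\delta$. So Step 2 applies with $K=D$. Decreasing $\delta$ again, we have
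\[
\alpha\leq\min\{\delta,C_\Lambda D^{-2a-1}\}\leq D^{-2a-1/2}.
\]
Now (i) follows from (\ref{m1}) and (\ref{m3}), and (ii) from (\ref{m2}) with $j=0$ and $t=D^2$.

For (iii), the function $t^{n/2}h_t(x_1,y)$ is nondecreasing in $t$ by (\ref{ly}). If $y\in B(x',r_{x'})$, then $D\leq d(x_1,y)\leq3D$. For such $y$, (\ref{gauss}) shows that this function increases by at least $cD^n/|B_D|$ between $t=c_0D^2$ and $t=D^2$, for a small fixed $c_0$. Using Lemma \ref{peak} at $x'$ and (\ref{m1}), we get
\[
cr_{x'}^a\leq\frac{D^n}{|B_D|}\int_{B(x',r_{x'})}v^s\leq C\big(\mathfrak m(D^2)-\mathfrak m(c_0D^2)\big)\leq CD^{-1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{finite}
If $N=n$, then $\int_M\varrho^{-n-1}<\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{sum}, it suffices to bound $\mathcal S_R$ uniformly for $R\geq1$, for one large $L$. For $x\in\cP_R$, let $l_x\in(0,\infty]$ be the distance from $x$ to $\cP\setminus\{x\}$. Define $D_x\geq L/2$ by
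\[
2D_xr_x=\min\{l_x,R\zeta(x)/2\}.
\]
By (\ref{cover}), $v\leq1/\varrho\leq6L/(r_x+d(x,\cdot))$ on $B(x,D_xr_x)$. Take $\delta$ from Lemma \ref{iso} with $\Lambda=6L$. We split $\cP_R$ into three classes.

\emph{(a) Points with $\nu(B(x,r_x))>\delta e_x$.} By Lemma \ref{sum}, they contribute at most $\frac14\mathcal S_R+C_L$ to $\mathcal S_R$. Lemma \ref{iso} applies to all other points.

\emph{(b) Other points with $l_x\geq R\zeta(x)/2$.} Lemma \ref{peak} at $o$ gives $v\geq c_1R^{-2}$ on $B(o,3R)$, with $c_1>0$ independent of $R$. Comparing with (ii), we get $e_x\leq C/r_x\leq Cc_1^{-1}\zeta(x)^{-2}$. The points of this class with $2^{-i-1}<\zeta(x)\leq2^{-i}$ are $2^{-i-2}R$-separated in $B(o,2R)$, so there are at most $C2^{in}$ of them. Since $\chi=\zeta^{n+3}$, the class contributes at most $Cc_1^{-1}\sum_i2^{-i}$.

\emph{(c) Other points with $l_x<R\zeta(x)/2$.} Choose $x'\in\cP$ with $d(x,x')=l_x=2D_xr_x$. Then $\zeta(x')\geq\zeta(x)/2$ and $r_{x'}\leq l_x/L\leq D_xr_x/2$. By (iii), $r_{x'}\leq CD_x^{-1/(2a)}r_x$. For large $L$ this gives $r_{x'}\leq r_x/2$, so $x'\in\cP_R$. It also gives $l_x/r_{x'}\leq C(r_x/r_{x'})^{2a+1}$. By (i),
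\[
\frac{|B(x',r_{x'})|}{r_{x'}^n}\geq\frac{|B(x,D_xr_x)|}{(3D_xr_x)^n}\geq c\,\frac{|B(x,r_x)|}{r_x^n}.
\]
Hence
\[
\chi(x)e_x\leq C\,\frac{r_{x'}}{r_x}\,\chi(x')e_{x'}\leq C\Big(\frac{l_x}{r_{x'}}\Big)^{-\frac1{2a+1}}\chi(x')e_{x'}.
\]
Fix $x'$ and $i\geq0$. The points $x$ assigned to $x'$ with $2^iL\leq l_x/r_{x'}<2^{i+1}L$ are $2^iLr_{x'}$-separated and lie in $B(x',2^{i+1}Lr_{x'})$. So their number is at most $C$. Summing over $i$ and $x'$, the class contributes at most $CL^{-1/(2a+1)}\mathcal S_R$. We fix $L$ so large that this is at most $\frac14\mathcal S_R$.

Adding the three contributions bounds $\mathcal S_R$ independently of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth2}]
By Lemma \ref{coarse}, Proposition \ref{finite} and H\"older's inequality,
\[
\nu(B(o,R))\leq C\sum_{i=1}^2R^{-i}|B(o,2R)|^{\frac i{n+1}}\Big(\int_M\varrho^{-n-1}\Big)^{1-\frac i{n+1}}\longrightarrow0\qquad\text{as }R\to\infty.
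\]
So $q\equiv1$ and $\mathcal B\equiv0$. In particular $v=w$. By (\ref{T}), $T$ is a constant $\lambda>0$ and $\nabla^2\phi=\lambda g$. A complete manifold carrying such a function is isometric to $\R^n$ \cite{Ta}, and then $\phi=\frac\lambda2|x-x_0|^2+\phi(x_0)$ for some $x_0$. From $T(x_0)=\lambda$ we get $\phi(x_0)=1/(2\lambda)$. Thus $v=2\lambda/(1+\lambda^2|x-x_0|^2)$, and $u$ is the bubble (\ref{bubble}).
\end{proof}

\end{document}
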